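\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Const}{\mathrm{C}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\mb}{\overline{m}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\lgs}[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Disordered harmonic crystal in any dimension]{Hydrodynamic limit for a disordered harmonic crystal in any dimension}
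\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the unpinned harmonic crystal in dimension $d\ge1$, with independent identically distributed masses of finite mean.
We show that, in hyperbolic scaling, elongation, momentum and energy follow the Euler equations for all locally Gibbs initial states if and only if the masses are not deterministic.
Earlier results concern $d=1$ and masses with a smooth compactly supported density, and they rely on Anderson localization.
We use no localization, and prove instead that the asymptotic velocity of the thermal energy vanishes whatever the spectral type.
The same proof rules out ballistic transport for the Anderson model, in every dimension and for every non-deterministic i.i.d.\ potential.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: introduction}

The subject of this paper is the lattice of harmonic oscillators with random masses $m_x>0$ and Hamiltonian
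$$
	H=\sum_{x\in\Z^d}e_x,\qquad e_x=\frac{p_x^2}{2m_x}+\frac12\sum_{i=1}^d r_{x,i}^2,\qquad r_{x,i}=q_{x+\hat e_i}-q_x ,
$$
where $\hat e_1,\dots,\hat e_d$ are the unit vectors. Hamilton's equations give three local conservation laws:
\begin{gather*}
	\dot r_{x,i}=\frac{p_{x+\hat e_i}}{m_{x+\hat e_i}}-\frac{p_x}{m_x},\qquad
	\dot p_x=\sum_i(r_{x,i}-r_{x-\hat e_i,i}),\\
	\dot e_x=\sum_i\Big(r_{x,i}\frac{p_{x+\hat e_i}}{m_{x+\hat e_i}}-r_{x-\hat e_i,i}\frac{p_x}{m_x}\Big).
\end{gather*}
If space and time are rescaled by the same large factor, the natural candidate for their limit is the Euler system
\begin{equation}\label{eq: Euler}
	\partial_t\mathbf r=\frac1{\mb}\nabla\mathbf p,\qquad \partial_t\mathbf p=\dive\mathbf r,\qquad \partial_t\mathbf e=\frac1{\mb}\dive(\mathbf p\,\mathbf r),
\end{equation}
with $\mb$ the mean mass. The first two equations express the homogenization of long waves. Given these two, the third says that the temperature profile does not move, and this is the delicate point.

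Theorem~\ref{the: main} in Section~\ref{sec: model} decides when \eqref{eq: Euler} holds for i.i.d.\ masses of finite mean: in every dimension, it holds exactly when the law of the masses is not a Dirac mass. Section~\ref{sec: mechanical} deals with elongation and momentum, and Section~\ref{sec: energy} with the energy. The main ingredient, the absence of ballistic transport, is established in Section~\ref{sec: velocity}.

\subsection{Clean crystal and disordered chain}
With equal masses, each phonon carries its energy at its own group velocity and the energy equation does not close, see \cite{dobrushin,dudnikova_spohn}.
Bernardin, Huveneers and Olla \cite{BHO} discovered that disorder restores \eqref{eq: Euler}. They proved convergence in mean for $d=1$, when the masses have a smooth density with compact support in $]0,\infty[$. Hannani \cite{hannani} treated the quantum chain. Hannani and Huveneers \cite{HH} obtained convergence in mean square for the classical and the quantum chain.

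In these three works the temperature is frozen because all but a vanishing fraction of the eigenmodes are localized. In the introduction of \cite{HH}, the result is predicted to persist in higher dimensions, with the caveat that a proof may be out of reach. Indeed, for $d\ge3$ one expects a positive fraction of extended modes. For the closely related Anderson model with weak uniform disorder, absolutely continuous spectrum has recently been announced \cite{openai}.

\subsection{Disordered harmonic crystal}
Much less than localization is needed in hyperbolic scaling. It is enough that energy put at the origin travels a distance $o(t)$ in time $t$. By the mean ergodic theorem, displacement divided by time converges to an operator $Q$, the asymptotic velocity, and we have to show that $Q=0$. There are two mechanisms.

On the singular part of the spectrum, we use the flux through a hyperplane. At a given frequency, the flux per unit area is bounded by a constant, as in Landauer's formula, and it vanishes if the absolutely continuous spectral density vanishes there.

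On the absolutely continuous part, we use that the ergodic theorem gives \emph{the same} velocity as $t\to+\infty$ and as $t\to-\infty$. This must remain true if the mass at the origin is resampled. But changing one mass adds a point scatterer, and such a scatterer alters a non-zero velocity with positive probability. The rigorous version of this argument, in Section~\ref{subsec: ac}, is a short computation with resolvents.

\subsection{Anderson model and related work}
Both arguments apply to the Anderson model. There, $Q=0$ means that the conductivity measure has no atom at zero frequency. Klein and M\"uller \cite[Section~2]{klein_mueller} observed that this holds in the region of complete localization, and left the general case as an open question. Theorem~\ref{the: no ballistic} answers it. Simon \cite{simon} had shown that pure point spectrum excludes ballistic motion. At weak disorder, diffusion is known on long time scales that depend on the coupling, see e.g.\ \cite{ESY}, but such results do not control the limit $t\to\infty$ at fixed disorder.

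Several of our tools are borrowed. The splitting into mechanical and thermal energy, and the use of an averaging lemma for the masses, come from \cite{BHO}. The Hilbert space of covariant operators is that of linear response theory \cite{BES,klein_mueller}. Asymptotic velocities are a standard tool for proving ballistic transport, see \cite{asch_knauf} and the survey \cite{DMY}. Traces per unit area are used for edge currents in \cite{KRS}, and the link between Landauer conductance and absolutely continuous spectrum in dimension one is the subject of \cite{BJLP}. Rank one perturbations and cyclic subspaces are classical in the spectral theory of random operators \cite{simon_wolff,jaksic_last}.

\section{Model and results}\label{sec: model}

As in \cite{BHO}, we work in a finite box with free boundary conditions and let its size go to infinity.

\subsection{Hamiltonian model}
Let $(m_x)_{x\in\Z^d}$ be i.i.d.\ random variables with values in $]0,\infty[$. Probability and expectation for the masses are written $\PP$ and $\E$, and $\mb=\E m_0$.

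It is convenient to index sites and edges by a single set of \emph{nodes} $\LL=\Z^d\times\{0,\dots,d\}$. The node $(x,0)$ is the site $x$, and $(x,i)$ is the edge $\{x,x+\hat e_i\}$ for $i\ge1$. The \emph{position} of $a=(x,i)$ is $\bar a=x$. Let $\Lambda_N=\{1,\dots,N\}^d$, and let $\LL_N$ consist of the sites of $\Lambda_N$ and of the edges with both ends in $\Lambda_N$. We set $r_{x,i}=(\nabla q)_{x,i}=q_{x+\hat e_i}-q_x$ on the edges of $\LL_N$, and $r_{x,i}=0$ on the other edges. The Hamiltonian is $\sum_{x\in\Lambda_N}e_x$. With $M$ the diagonal matrix of the masses, the dynamics is
\begin{equation}\label{eq: motion}
	\dot r=\nabla M^{-1}p,\qquad \dot p=-\nabla^*r .
\end{equation}

The wave function $\xi=(r,\ii M^{-1/2}p)\in\ell^2(\LL_N)$ then satisfies
$$
	\xi(t)=U_N(t)\xi(0),\qquad U_N(t)=\ed^{-\ii tD_N},\qquad
	D_N=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},\qquad B=\nabla M^{-1/2},
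$$
and $e_x=\frac12\sum_{\bar a=x}|\xi(a)|^2$. The real symmetric matrix $D_N$ is the restriction to $\LL_N\times\LL_N$ of the matrix $D$ given on $\LL$ by
\begin{equation}\label{eq: D}
\begin{split}
	(D\psi)(x,i)&=m_{x+\hat e_i}^{-1/2}\,\psi(x+\hat e_i,0)-m_x^{-1/2}\,\psi(x,0)\qquad(i\ge1),\\
	(D\psi)(x,0)&=m_x^{-1/2}\sum_{i=1}^d\big(\psi(x-\hat e_i,i)-\psi(x,i)\big).
\end{split}
\end{equation}

\subsection{Locally Gibbs states}
Assume that $\mb<\infty$. We take profiles on $[0,1]^d$ such that
\begin{equation}\label{eq: profiles}
	\beta\in\cC^0,\quad \beta_-:=\min\beta>0,\qquad \mathsf p\in\cC^0,\qquad \mathsf r=\nabla\mathsf q\ \text{ with }\ \mathsf q\in\cC^1 .
\end{equation}
For $d=1$, the last condition only says that $\mathsf r$ is continuous. The initial state is the Gaussian measure on $\Ran\nabla\times\R^{\Lambda_N}$ with density proportional to
\begin{equation}\label{eq: local Gibbs}
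	\exp\Big\{-\frac12\sum_{x}\beta(\tfrac xN)\,m_x\Big(\frac{p_x}{m_x}-\frac{\mathsf p(x/N)}{\mb}\Big)^2-\frac12\sum_{(x,i)}\beta(\tfrac xN)\big(r_{x,i}-\mathsf r_i(\tfrac xN)\big)^2\Big\},
\end{equation}
where the sums run over the sites and the edges of $\LL_N$. Its expectation is written $\lgs{\cdot}$.

\subsection{Evolution of the locally conserved quantities}
Let $\mathbf q$ be the finite energy solution of $\mb\,\partial_t^2\mathbf q=\Delta\mathbf q$ in $[0,1]^d$, with Neumann boundary conditions and initial data $\mathbf q=\mathsf q$, $\mb\,\partial_t\mathbf q=\mathsf p$. It is given by a cosine series. The functions
$$
	\mathbf r=\nabla\mathbf q,\qquad \mathbf p=\mb\,\partial_t\mathbf q,\qquad
	\mathbf e=\frac{\mathbf p^2}{2\mb}+\frac{|\mathbf r|^2}2+\frac1\beta
$$
solve \eqref{eq: Euler} in the sense of distributions. For $f\in\cC^0([0,1]^d)$, let $\mathcal R(f,t)$, $\mathcal P(f,t)$ and $\mathcal E(f,t)$ be the integrals of $f$ against $\mathbf r(\cdot,t)$, $\mathbf p(\cdot,t)$ and $\mathbf e(\cdot,t)$. The corresponding empirical fields are
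$$
	(\mathcal R_N,\mathcal P_N,\mathcal E_N)(f,t)=\frac1{N^d}\sum_{x\in\Lambda_N}f(x/N)\,(r_x,p_x,e_x)(Nt),\qquad r_x=(r_{x,i})_{1\le i\le d}.
$$

\begin{Theorem}\label{the: main}
Let $d\ge1$, and let the masses be i.i.d.\ and positive, with $\mb<\infty$.
\begin{enumerate}
\item[(a)] Assume that the law of $m_0$ is not a Dirac mass. Then $\PP$-almost surely, for all profiles satisfying \eqref{eq: profiles}, all $f\in\cC^0([0,1]^d)$, all $T>0$ and $\mathcal Z\in\{\mathcal R,\mathcal P,\mathcal E\}$, we have as $N\to\infty$
\begin{gather}
	\sup_{|t|\le T}\big|\lgs{\mathcal Z_N(f,t)}-\mathcal Z(f,t)\big|\ \to\ 0,\label{eq: mean limit}\\
	\sup_{t\in\R}\,\lgs{\,|\mathcal Z_N(f,t)-\lgs{\mathcal Z_N(f,t)}|^4}=\mathcal O(N^{-2d}).\label{eq: fourth moment}
\end{gather}
\item[(b)] Assume that the law of $m_0$ is a Dirac mass. Then for every $t>0$ there are smooth $\beta$ and $f$ such that, with $\mathsf r=0$ and $\mathsf p=0$, $\lgs{\mathcal E_N(f,t)}$ does not converge to $\mathcal E(f,t)$.
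\end{enumerate}
\end{Theorem}

In case (a), the Borel--Cantelli lemma shows that $\mathcal Z_N(f,t)\to\mathcal Z(f,t)$ almost surely for each $f$ and $t$, however the initial states for different $N$ are coupled. The masses may take only two values, and they need not be bounded away from $0$ or $\infty$.

The theorem is a consequence of the following result.

\begin{Theorem}\label{the: no ballistic}
Let $d\ge1$, and let $D$ be either
\begin{enumerate}
\item[(i)] the operator \eqref{eq: D} on $\ell^2(\LL)$, with i.i.d.\ positive masses, or
\item[(ii)] the Anderson operator $(D\psi)(x)=\sum_{|y-x|=1}\psi(y)+v_x\psi(x)$ on $\ell^2(\LL)$, with i.i.d.\ real $v_x$, where now $\LL=\Z^d$ and $\bar a=a$.
\end{enumerate}
Assume only that the single site law is not a Dirac mass. Then $D$ is almost surely essentially self-adjoint on finitely supported functions and, for every $a\in\LL$,
$$
	\lim_{|t|\to\infty}\ \frac1{t^2}\,\E\sum_{b\in\LL}|\bar b-\bar a|^2\,\big|\langle\delta_b,\ed^{-\ii tD}\delta_a\rangle\big|^2=0 .
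$$
\end{Theorem}

\begin{Remark}
Independence is needed only in Lemma~\ref{lem: cut}, to control very light masses, and in Section~\ref{subsec: ac}. The proof of Theorem~\ref{the: main}(a) therefore covers stationary ergodic masses with finite mean and a positive lower bound in two cases. The first is when $D$ has almost surely no absolutely continuous spectrum. The second is when the conditional law of $m_0$ given the other masses is almost surely not a Dirac mass.
\end{Remark}

\begin{Remark}
The method gives no rate in Theorem~\ref{the: no ballistic}, and in particular no diffusive bound. For $d=1$ and smooth densities, localization freezes the temperature on much longer time scales \cite{BHO}. We do not recover that statement, which is not expected to hold for $d\ge3$.
\end{Remark}

\section{Evolution of $\mathcal R_N$ and $\mathcal P_N$}\label{sec: mechanical}

For vectors and matrices indexed by (part of) $\LL_N$ we use the normalized norms
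$$
	|\psi|_N^2=N^{-d}\sum_a|\psi(a)|^2,\qquad \|K\|_N^2=N^{-d}\Tr K^*K ,
$$
while $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. A function $f$ on $[0,1]^d$ acts on $\ell^2(\LL_N)$ as multiplication by $f(\bar a/N)$.

We will often apply the multiparameter ergodic theorem \cite[Chapter~6]{krengel} in the following form. If $(Z_x)$ is a stationary ergodic integrable field, then almost surely
\begin{equation}\label{eq: ergodic}
	N^{-d}\sum_{x\in\Lambda_N}g(x/N)Z_x\ \to\ \E Z_0\int g\qquad\text{for every Riemann integrable }g .
\end{equation}
Only countably many fields occur, and they do not depend on the profiles. In Sections~\ref{sec: mechanical} and~\ref{sec: energy} we fix a realization of the masses outside the resulting null set. Constants $\Const$ may depend on this realization and on the profiles, but not on $N$.

\subsection{Averaging lemma}
For $w:\Lambda_N\to\R$, let $\mathcal N(w)^2=|M^{1/2}w|_N^2+N^2|\nabla w|_N^2$.

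\begin{Lemma}\label{lem: averaging}
Let $g$ be continuous, and let $g_N$ satisfy $\max_{x\in\Lambda_N}|g_N(x)-g(x/N)|\to0$. Then
$$
	\sup_{\mathcal N(w)\le1}\Big|N^{-d}\sum_{x\in\Lambda_N}(m_x-\mb)\,g_N(x)\,w_x\Big|\ \to\ 0 .
$$
\end{Lemma}

\begin{proof}
Let $\mathcal N(w)\le1$, and let $\overline w$ be the average of $w$. The Poincar\'e inequality gives $|w-\overline w|_N\le\Const$. Moreover
$$
	\overline w^{\,2}\,N^{-d}\sum_x\min(m_x,1)\le2|M^{1/2}w|_N^2+2|w-\overline w|_N^2\le\Const ,
$$
so that $|w|_N\le\Const$ by \eqref{eq: ergodic}.

Given an integer $L$, let $m^>_x=m_x1_{\{m_x>L\}}$ and $m_x^<=m_x-m_x^>$, and write
$$
	m_x-\mb=(m_x^<-\E m_0^<)+m_x^>-\E m_0^>.
$$
By the Cauchy--Schwarz inequality, the last two terms contribute at most $\Const(N^{-d}\sum_xm_x^>)^{1/2}+\Const\,\E m_0^>$. The limit of this bound as $N\to\infty$ vanishes as $L\to\infty$.

For the first term, cut $[0,1]^d$ into $n^d$ equal cubes, and replace $w$ by its average on each of the corresponding boxes. By the Poincar\'e inequality in these boxes, the error is at most $\Const L/n$. The averages are bounded by $\Const n^{d/2}$, so that what remains tends to $0$ uniformly in $w$ by \eqref{eq: ergodic}. Let $N\to\infty$, then $n\to\infty$, and finally $L\to\infty$.
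\end{proof}

\subsection{Convergence to the linear wave equation}\label{subsec: wave}
For a pair $\Psi=(\mathsf r,\mathsf p)$ of profiles, possibly complex, let $\|\Psi\|^2=\int(|\mathsf r|^2+|\mathsf p|^2/\mb)$. This norm is conserved by the wave equation. For continuous $\Psi$, define $J_N\Psi\in\ell^2(\LL_N)$ by
$$
	(J_N\Psi)(x,i)=\mathsf r_i(x/N)\quad(i\ge1),\qquad (J_N\Psi)(x,0)=\ii\,m_x^{1/2}\,\mathsf p(x/N)/\mb .
$$
By \eqref{eq: ergodic}, $|J_N\Psi|_N\to\|\Psi\|$.

For $k\in\{0,1,\dots\}^d$, let $\varphi_k(y)=\prod_i\cos(\pi k_iy_i)$ and $\nu_k=\pi|k|/\sqrt{\mb}$. We call \emph{elementary} any finite linear combination of the following solutions of the wave equation:
$$
	\Psi_0(t)=(0,1),\qquad \Psi_k^\pm(t)=\ed^{\mp\ii\nu_kt}\,(\nabla\varphi_k,\mp\ii\nu_k\mb\,\varphi_k)\quad(k\neq0).
$$

\begin{Lemma}\label{lem: modes}
If $\Psi(t)$ is elementary, then $\sup_{|t|\le T}|U_N(Nt)J_N\Psi(0)-J_N\Psi(t)|_N\to0$.
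\end{Lemma}

\begin{proof}
Since $D_NJ_N\Psi_0=0$, it is enough to consider $\Psi_k^\pm$. The function $\varphi_k^N(x)=\prod_i\cos(\pi k_i(x_i-\frac12)/N)$ satisfies
\begin{equation}\label{eq: Neumann}
	N^2\nabla^*\nabla\varphi_k^N=\lambda_{k,N}\,\varphi^N_k,\qquad \lambda_{k,N}=4N^2\sum_i\sin^2\frac{\pi k_i}{2N}.
\end{equation}
Let $\nu=\pm(\lambda_{k,N}/\mb)^{1/2}$ and $\zeta=(N\nabla\varphi_k^N,\nu M^{1/2}\varphi_k^N)$. Then $\nu\to\pm\nu_k$ and $|\zeta-J_N\Psi_k^\pm(0)|_N\to0$. Furthermore
$$
	(ND_N-\nu)\zeta=(0,g),\qquad g=\nu^2M^{-1/2}(\mb-M)\varphi_k^N .
$$
For $|t|\le T$ and $s\in\R$ we have $|\ed^{-\ii ts}-\ed^{-\ii t\nu}|^2\le\Const(s-\nu)^2/(1+s^2)$. Hence, by the spectral theorem,
\begin{align*}
	|U_N(Nt)\zeta-\ed^{-\ii t\nu}\zeta|_N^2&\le\Const N^{-d}\langle g,(1+N^2B^*B)^{-1}g\rangle\\
	&=\Const\sup_{\mathcal N(w)\le1}\big|N^{-d}\langle g,M^{1/2}w\rangle\big|^2 .
\end{align*}
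This tends to $0$ by Lemma~\ref{lem: averaging}.
\end{proof}

We return to the state \eqref{eq: local Gibbs}, and write $\Psi(t)=(\mathbf r,\mathbf p)(\cdot,t)$. At time $0$, $\lgs{p_x}=m_x\mathsf p(x/N)/\mb$, and $\lgs r$ is the element of $\Ran\nabla$ that minimizes the second sum in \eqref{eq: local Gibbs}. The discrete gradient of $N\mathsf q(\cdot/N)$ is a competitor, for which this sum is $o(N^d)$. Therefore $|\lgs{\xi(0)}-J_N\Psi(0)|_N\to0$.

Cosine polynomials are dense in $H^1$ and in $L^2$. For every $\varepsilon>0$, there is thus a real elementary solution $\Psi^\varepsilon$ such that $\|\Psi(t)-\Psi^\varepsilon(t)\|\le\varepsilon$ for all $t$. Since $U_N$ is unitary, Lemma~\ref{lem: modes} yields
\begin{equation}\label{eq: strong}
	\limsup_{N\to\infty}\ \sup_{|t|\le T}\big|\lgs{\xi(Nt)}-J_N\Psi^\varepsilon(t)\big|_N\le\varepsilon .
\end{equation}
The fields $\mathcal R_N$ and $\mathcal P_N$ are linear forms in $\xi(Nt)$. They are bounded for $|\cdot|_N$ uniformly in $N$, because $N^{-d}\sum_xm_x\le\Const$. Evaluated on $J_N\Psi^\varepsilon(t)$, they converge uniformly in $t$ to the fields of $\Psi^\varepsilon(t)$, by \eqref{eq: ergodic}. Letting $\varepsilon\to0$, we obtain \eqref{eq: mean limit} for $\mathcal R$ and $\mathcal P$.

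\section{Evolution of the energy $\mathcal E_N$}\label{sec: energy}

\subsection{Main decomposition of the energy}
Let $\widetilde\xi=\xi-\lgs\xi$, and let $C_N=\lgs{\widetilde\xi(0)\widetilde\xi(0)^*}$ be the initial covariance matrix. We read from \eqref{eq: local Gibbs} that
\begin{equation}\label{eq: covariance}
	0\le C_N\le1/\beta_- .
\end{equation}
Following \cite{BHO}, we write $\lgs{\mathcal E_N(f,t)}=\mathcal A_N(f,t)+\mathcal F_N(f,t)$, with
\begin{align*}
	\mathcal A_N(f,t)&=\frac1{2N^d}\big\langle\lgs{\xi(Nt)},f\lgs{\xi(Nt)}\big\rangle,\\
	\mathcal F_N(f,t)&=\frac1{2N^d}\Tr\big(f\,U_N(Nt)\,C_N\,U_N(Nt)^*\big).
\end{align*}
The quadratic form in $\mathcal A_N$ is uniformly bounded for $|\cdot|_N$. So \eqref{eq: strong} and \eqref{eq: ergodic} give, as above,
$$
	\mathcal A_N(f,t)\ \to\ \int f\,\Big(\frac{\mathbf p^2}{2\mb}+\frac{|\mathbf r|^2}2\Big)(y,t)\,\dd y
$$
uniformly for $|t|\le T$. To prove \eqref{eq: mean limit} for $\mathcal E$, it remains to show that
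\begin{equation}\label{eq: thermal}
	\mathcal F_N(f,0)\to\int\frac f\beta,\qquad \sup_{|t|\le T}|\mathcal F_N(f,t)-\mathcal F_N(f,0)|\to0 .
\end{equation}

\subsection{Initial thermal energy}\label{subsec: initial}
The kinetic part of $\mathcal F_N(f,0)$ is $\frac12N^{-d}\sum_x(f/\beta)(x/N)$. For the potential part, write $\widetilde r(0)=\nabla\widetilde q$ with $\sum_x\widetilde q_x=0$. On the space of functions with zero sum, $\widetilde q$ is a centered Gaussian vector with inverse covariance $\nabla^*\beta\nabla$. Hence, for $g\in\cC^1$,
$$
	\lgs{\,\langle\nabla(g\widetilde q),\beta\,\nabla\widetilde q\rangle\,}=(1-N^{-d})\sum_xg(x/N).
$$
We have $\nabla(g\widetilde q)_{x,i}=g(x/N)\,\widetilde r_{x,i}+\mathcal O(N^{-1})\,\widetilde q_{x+\hat e_i}$. The contribution of the second term is at most $\Const N^{d/2-1}\lgs{\|\widetilde q\|^2}^{1/2}$. The eigenvalues \eqref{eq: Neumann} satisfy $\lambda_{k,N}\ge4|k|^2$ for $k\in\{0,\dots,N-1\}^d$. Summing over these $k$,
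$$
	\lgs{\|\widetilde q\|^2}\le\frac1{\beta_-}\sum_{k\ne0}\frac{N^2}{\lambda_{k,N}}=o(N^{d+2}).
$$
It follows that $N^{-d}\sum_{(x,i)}(g\beta)(x/N)\lgs{\widetilde r_{x,i}^{\,2}}\to\int g$. By \eqref{eq: covariance}, this extends to all continuous $g$. The choice $g=f/\beta$ gives the first limit in \eqref{eq: thermal}.

\subsection{Convergence of $\mathcal F_N(f,t)$}
Let $X_i$ be the multiplication by the coordinate $\bar a_i$. Here is the finite volume form of Theorem~\ref{the: no ballistic}, which is proved in Section~\ref{subsec: finite volume}.

\begin{Proposition}\label{prop: finite volume}
If the law of $m_0$ is not a Dirac mass then, almost surely, for all $T>0$ and $1\le i\le d$,
$$
	\sup_{|t|\le T}\ \frac1N\,\big\|[X_i,U_N(Nt)]\big\|_N\ \to\ 0 .
$$
\end{Proposition}

By \eqref{eq: covariance} and density, we may assume that $f$ is Lipschitz. Let $U=U_N(Nt)$. Then
$$
	|\mathcal F_N(f,t)-\mathcal F_N(f,0)|=\frac1{2N^d}\big|\Tr\big(C_NU^*[f,U]\big)\big|\le\Const\,\|[f,U]\|_N .
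$$
Comparing matrix entries, we see that $\|[f,U]\|_N^2\le\Const N^{-2}\sum_i\|[X_i,U]\|_N^2$. The second limit in \eqref{eq: thermal} now follows from Proposition~\ref{prop: finite volume}. The only property of the initial state used in this step is \eqref{eq: covariance}.

\subsection{Fluctuations}
The real vector $(r,M^{-1/2}p)$ evolves by orthogonal transformations. At all times it is thus Gaussian, with covariance at most $1/\beta_-$ and with a mean of squared norm at most $\Const N^d$. Each component of $N^d\mathcal R_N$ and $N^d\mathcal P_N$ is a linear form in this vector, of squared norm at most $\Const N^d$. Also, $N^d\mathcal E_N$ is a quadratic form with a bounded diagonal matrix. The three fields therefore have variance at most $\Const N^{-d}$. For a polynomial of degree at most two in a Gaussian vector, the fourth central moment is at most a universal constant times the square of the variance. This proves \eqref{eq: fourth moment}, and completes the proof of Theorem~\ref{the: main}(a).

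\subsection{Equal masses}
We prove Theorem~\ref{the: main}(b). After a change of the time unit, $m_x=1$. Take $f(y)=\cos(\pi y_1)$ and $1/\beta=1+\varepsilon f$ with $0<\varepsilon<1/2$. The orthogonal projection $\Pi_N$ on $\Ran\nabla\oplus\ell^2(\Lambda_N)$ commutes with $U=U_N(Nt)$. The matrix $C_N$ is the inverse of $\Pi_N\beta\Pi_N$ on this subspace. With $\hat f=\Pi_Nf\Pi_N$, we thus have $C_N=\Pi_N+\varepsilon\hat f+\mathcal O(\varepsilon^2)$ in operator norm, and
\begin{equation}\label{eq: clean}
	\mathcal F_N(f,0)-\mathcal F_N(f,t)=\frac\varepsilon4\,\|[\hat f,U]\|_N^2+\mathcal O(\varepsilon^2)
\end{equation}
uniformly in $N$.

Let $\sigma(w)=2(\sum_i\sin^2(\pi w_i/2))^{1/2}$, and let $\phi_k$ be the normalization of $\varphi_k^N$ in $\ell^2(\Lambda_N)$. The vectors $\zeta_k=2^{-1/2}(\nabla\phi_k/\sigma(k/N),\phi_k)$, $k\neq0$, are orthonormal eigenvectors of $D_N$ with eigenvalues $\sigma(k/N)$. Let $k/N$ stay in a compact subset of $]0,1[^d$, and let $l=k+\hat e_1$. Then $\langle\phi_k,f\phi_l\rangle=\frac12+\mathcal O(1/N)$, and a summation by parts gives
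$$
	\langle\nabla\phi_k,f\nabla\phi_l\rangle=\sigma(l/N)^2\langle\phi_k,f\phi_l\rangle+\mathcal O(1/N).
$$
Hence $\langle\zeta_k,\hat f\zeta_l\rangle=\frac12+\mathcal O(1/N)$. Keeping only these matrix elements, we get
$$
	\liminf_{N\to\infty}\|[\hat f,U]\|_N^2\ge\int_{[0,1]^d}\sin^2\big(\tfrac t2\,\partial_1\sigma(w)\big)\,\dd w>0 .
$$
For small $\varepsilon$, the left side of \eqref{eq: clean} therefore stays away from $0$. On the other hand $\mathcal A_N=0$, and $\mathcal F_N(f,0)\to\int f/\beta=\mathcal E(f,t)$ by Section~\ref{subsec: initial}. This proves the claim.

\section{Asymptotic velocity: absence of ballistic transport}\label{sec: velocity}

This section does not use the results of the two previous ones, and it treats both operators of Theorem~\ref{the: no ballistic} at once. In both cases $D$ is a real symmetric matrix, and $D(a,b)=0$ unless $|\bar a-\bar b|\le1$. We write $\omega=(\omega_x)$ for the masses or the potential, $\theta_x$ for the shifts, and $\cC=\{a\in\LL:\bar a=0\}$. By symmetry, it suffices to study $X=X_1$.

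\subsection{Covariant operators}\label{subsec: covariant}
A random matrix $K$ on $\LL$ is \emph{covariant} if $K_{\theta_x\omega}(a,b)=K_\omega(a+x,b+x)$. If $K$ is covariant with non-negative entries, stationarity gives the mass transport identity
\begin{equation}\label{eq: mass transport}
	\E\sum_{a\in\cC}\sum_{b\in\LL}K(a,b)=\E\sum_{b\in\cC}\sum_{a\in\LL}K(a,b).
\end{equation}
Let $\cK_2$ be the Hilbert space of covariant matrices with scalar product and norm
$$
	(K,K')=\E\sum_{a\in\cC}\langle K\delta_a,K'\delta_a\rangle,\qquad\|K\|_2^2=(K,K).
$$
Let $\cK_\infty$ be the subspace of those whose operator norm is essentially bounded. For $A\in\cK_\infty$, $\|A\|$ denotes this essential bound. By truncation, $\cK_\infty$ is dense in $\cK_2$. By \eqref{eq: mass transport}, $\|K^*\|_2=\|K\|_2$. So left and right multiplication by $A\in\cK_\infty$ are commuting operators on $\cK_2$, of norm at most $\|A\|$.

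The next lemma takes care of light masses. If the masses are bounded from below, or for the Anderson model, it is obvious with $h=X$.

\begin{Lemma}\label{lem: cut}
Almost surely, $D$ is essentially self-adjoint on finitely supported functions. There are a constant $\kappa$ and a random function $h:\LL\to\Z$ such that the diagonal matrix $Y=h-X$ belongs to $\cK_2$, and
\begin{equation}\label{eq: cut}
	|D(a,b)|\le\kappa\quad\text{whenever}\quad h(a)\ne h(b).
\end{equation}
\end{Lemma}

\begin{proof}
Consider the operator \eqref{eq: D}. Call a site $x$ light if $m_x<\kappa^{-2}$, and choose $\kappa$ so that this has probability at most $1/(4d)$. Join two nodes if $|D(a,b)|>\kappa$, and call the connected components clusters. A cluster is either a single node, or a connected set of light sites together with the adjacent edges. The probability that a self-avoiding path of $n$ steps through light sites starts from a given site is at most $2^{-n}$. So all clusters are finite, and the diameter of the cluster of a given node has exponential tails. We define $h(a)$ as the minimum of $\bar b_1$ over the nodes $b$ in the cluster of $a$. Then $Y\in\cK_2$ and \eqref{eq: cut} holds.

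Let $\chi$ be the indicator of the union of the clusters containing a node with position in $[-n,n]^d$. This set is finite. The entries of $[D,\chi]$ are bounded by $\kappa$, and they vanish unless both positions lie outside $]-n,n[^d$. If $\psi\in\ell^2$ satisfies $D^*\psi=\pm\ii\psi$, then
$$
	2\|\chi\psi\|^2=|\langle\psi,[D,\chi]\psi\rangle|\le\Const\sum_{|\bar a|\ge n}|\psi(a)|^2 .
$$
Letting $n\to\infty$, we find $\psi=0$.
\end{proof}

The maps $\alpha_tK=\ed^{\ii tD}K\ed^{-\ii tD}$ form a strongly continuous unitary group on $\cK_2$. Let $\mathcal Q_0$ be the orthogonal projection on its invariant vectors. By von Neumann's ergodic theorem,
\begin{equation}\label{eq: von Neumann}
	\mathcal M_tK:=\frac1t\int_0^t\alpha_sK\,\dd s\ \to\ \mathcal Q_0K\qquad\text{as }t\to+\infty\text{ and as }t\to-\infty .
\end{equation}
We define the velocity and the asymptotic velocity by
$$
	V(a,b)=\ii D(a,b)\big(h(b)-h(a)\big),\qquad Q=\mathcal Q_0V .
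$$
By Lemma~\ref{lem: cut}, $V\in\cK_2$. Let $V^{(L)}(a,b)=V(a,b)1_{\{|V(a,b)|\le L\}}$ and $Q^{(L)}=\mathcal Q_0V^{(L)}$. Then $V^{(L)}\in\cK_\infty$, and $Q^{(L)}\to Q$ in $\cK_2$. Along a subsequence, almost surely, $Q^{(L)}\delta_a\to Q\delta_a$ for all $a$.

By \eqref{eq: von Neumann}, $Q^{(L)}$ belongs to $\cK_\infty$, is self-adjoint, and commutes with $D$ almost surely. Since $D$ is real and $V^{(L)}$ is purely imaginary, the entrywise complex conjugate of $\mathcal M_tV^{(L)}$ is $-\mathcal M_{-t}V^{(L)}$. The two limits in \eqref{eq: von Neumann} being equal, we conclude that
\begin{equation}\label{eq: imaginary}
	\text{the entries of $Q^{(L)}$ and of $Q$ are purely imaginary.}
\end{equation}

\begin{Lemma}\label{lem: ballistic}
For $a\in\cC$,
$$
	X\ed^{-\ii tD}\delta_a=t\,\ed^{-\ii tD}Q\delta_a+\rho_a(t),
$$
where $\E\|\rho_a(t)\|^2\le\Const(1+t^2)$, and $\E\|\rho_a(t)\|^2=o(t^2)$ as $|t|\to\infty$.
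\end{Lemma}

\begin{proof}
Let $h_n=\max(-n,\min(h,n))$. By \eqref{eq: cut}, $V_n=\ii[D,h_n]$ is bounded. Hence $h_n$ preserves the domain of $D$ and, with $\psi_s=\ed^{-\ii sD}\delta_a$,
$$
	h_n\psi_t=\ed^{-\ii tD}\Big(h_n\delta_a+\int_0^t\ed^{\ii sD}V_n\psi_s\,\dd s\Big).
$$
The entries of $V_n$ converge to those of $V$ and are dominated by them. By \eqref{eq: mass transport},
$$
	\E\sum_b\Big(\sum_c|V(b,c)|\,|\psi_s(c)|\Big)^2\le\Const\,\E\sum_c\|V\delta_c\|^2|\psi_s(c)|^2\le\Const\|V\|_2^2 .
$$
By dominated convergence, the identity above therefore holds with $h$ and $V$ in place of $h_n$ and $V_n$. Since $h=X+Y$ and $X\delta_a=0$, we obtain
$$
	\rho_a(t)=\ed^{-\ii tD}\big(t(\mathcal M_tV-Q)+Y-\alpha_tY\big)\delta_a .
$$
The claim follows from \eqref{eq: von Neumann}.
\end{proof}

In view of this lemma, Theorem~\ref{the: no ballistic} is equivalent to $Q=0$.

From now on, $z=E+\ii\eta$ with $\eta>0$, and $G=(D-z)^{-1}$. The spectral measure of a vector $\psi$ is $\mu_\psi$, and $\mu_\psi'$ is the density of its absolutely continuous part. We will use the classical facts that, for Lebesgue almost every $E$, as $\eta\to0$,
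$$
	\frac{\mu_\psi([E-\eta,E+\eta])}{2\eta}\to\mu_\psi'(E),
$$
and $\langle\psi,G\psi\rangle$ has a finite limit with imaginary part $\pi\mu'_\psi(E)$. The projection $P_{\mathrm s}$ on the singular subspace of $D$, point spectrum included, is measurable and covariant \cite[Chapter~V]{carmona_lacroix}.

\subsection{Singular spectrum}\label{subsec: singular}
The following result uses only stationarity and the conclusions of Lemma~\ref{lem: cut}.

\begin{Proposition}\label{prop: singular}
$P_{\mathrm s}Q=0$.
\end{Proposition}

\begin{proof}
Fix $R$ and $L$, and let $P=P_{\mathrm s}1_{[-R,R]}(D)$ and $A=PQ^{(L)}$. Then $A=PAP\in\cK_\infty$ is self-adjoint and commutes with $D$. We are going to show that
\begin{equation}\label{eq: AV}
	(A,V)=0 .
\end{equation}
As $A$ is invariant, $(A,V)=(A,Q)$. Letting $L\to\infty$ in \eqref{eq: AV} thus gives $\|PQ\|_2^2=0$, and we conclude by letting $R\to\infty$.

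\smallskip
\noindent\emph{Step 1: flux through a surface.}
Let $j_n=\ii[D,1_{\{h>n\}}]$ for $n\in\Z$. By \eqref{eq: cut}, $\|j_n\|\le\Const$. Entrywise, $V=\sum_nj_n$ and $|V|=\sum_n|j_n|$. Write $j=j_0$ and $\chi=1_{\{h>0\}}$. Let $\Pi$ be the projection on the set of nodes $a$ with $j\delta_a\ne0$, so that $j=\Pi j\Pi$.

The operators $j$ and $\Pi$ are covariant under the transverse shifts, that is, the $\theta_x$ with $x_1=0$. For such operators, we define the trace per unit area by
$$
	\tr K=\E\sum_{a\in\mathcal S}\langle\delta_a,K\delta_a\rangle,\qquad\mathcal S=\bigcup_{n\in\Z}(\cC+n\hat e_1).
$$
The shift by $-n\hat e_1$ maps $j_n$ to $j$, and $\cC$ to $\cC-n\hat e_1$. Therefore
\begin{gather*}
	(A,V)=\sum_n\E\sum_{a\in\cC}\langle A\delta_a,j_n\delta_a\rangle=\tr(\Pi A\Pi j),\\
	\tr\Pi=\sum_n\sum_{a\in\cC}\PP(j_n\delta_a\ne0)\le\E\sum_{a\in\cC}\ \sum_{|\bar b|\le1}|h(a)-h(b)|<\infty .
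\end{gather*}
Consider the algebra of transversally covariant operators $K=\Pi K\Pi$ with essentially bounded norm. On it, $|\tr K|\le\|K\|\tr\Pi$. Moreover $\tr(KK')=\tr(K'K)$, by the analog of \eqref{eq: mass transport} for the transverse shifts.

Let $W=\sqrt\eta\,\Pi GP$. Since $\frac\eta\pi\int GG^*\dd E=1$ and $A$ commutes with $G$, we have for every $\eta>0$
\begin{equation}\label{eq: flux}
	(A,V)=\frac1\pi\int_\R\tr(WAW^*j)\,\dd E .
\end{equation}
For $|E|\ge R+1$ we have $\|W\|^2\le\eta/(|E|-R)^2$. This justifies the use of Fubini's theorem, and shows that these energies do not contribute as $\eta\to0$. It remains to prove that the integrand is bounded uniformly in $z$, and that it tends to $0$ for almost every $E$.

\smallskip
\noindent\emph{Step 2: a uniform bound.}
From $[D,\chi]=(D-\bar z)\chi-\chi(D-z)-2\ii\eta\chi$, we get
$$
	G^*jG=\ii\,(\chi G-G^*\chi-2\ii\eta\,G^*\chi G).
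$$
Since $\|G\|\le1/\eta$, it follows that $\|W^*jW\|\le4$.

Let $\Gamma=WW^*$, and let $W=\Gamma^{1/2}\Theta$ be the polar decomposition. The partial isometry $\Theta$ is the strong limit of $(\Gamma+1/n)^{-1/2}W$, so it is measurable and transversally covariant. The operators
$$
	\hat A=\Theta A\Theta^*,\qquad Z=\Gamma^{1/2}j\,\Gamma^{1/2}=\Theta\,(W^*jW)\,\Theta^*
$$
belong to the algebra of Step~1. They satisfy $\|\hat A\|\le\|A\|$, $\|Z\|\le4$, and
$$
	\tr(WAW^*j)=\tr(\hat AZ).
$$
In particular, the integrand in \eqref{eq: flux} is bounded by $4\|A\|\tr\Pi$.

\smallskip
\noindent\emph{Step 3: the limit $\eta\to0$.}
We have $\Gamma(a,a)\le\im\langle P\delta_a,GP\delta_a\rangle$, and the spectral measure of $P\delta_a$ is singular. So for every $\omega$, $\Gamma(a,a)\to0$ for almost every $E$. By Fubini's theorem, for almost every $E$, this holds almost surely for all $a$. Fix such an $E$.

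For $\varepsilon>0$, let $\Pi_+=1_{]\varepsilon,\infty[}(\Gamma)$ and $\Pi_-=\Pi-\Pi_+$. Since $\Pi_+\le\Pi$ and $\Pi_+\le\Gamma/\varepsilon$, dominated convergence gives
$$
	\tr\Pi_+\le\E\sum_{a\in\mathcal S}\min\big(\Pi(a,a),\Gamma(a,a)/\varepsilon\big)\ \to\ 0\qquad\text{as }\eta\to0 .
$$
Now write $Z=\Pi_-Z\Pi_-+\Pi_+Z+\Pi_-Z\Pi_+$. The first term has norm at most $\varepsilon\|j\|$. For the other two, we use cyclicity and the bound $|\tr(K\Pi_+)|=|\tr(\Pi_+K\Pi_+)|\le\|K\|\tr\Pi_+$. This gives
$$
	|\tr(\hat AZ)|\le\|A\|\big(\varepsilon\|j\|\tr\Pi+8\tr\Pi_+\big).
$$
Letting $\eta\to0$ and then $\varepsilon\to0$, we see that the integrand in \eqref{eq: flux} tends to $0$. This proves \eqref{eq: AV}.
\end{proof}

\subsection{Absolutely continuous spectrum}\label{subsec: ac}
Let $o$ be the node corresponding to the site $0$. Let $u=Q\delta_o$, and let $\mathcal H_o$ be the cyclic subspace generated by $D$ and $\delta_o$. We first note that, almost surely,
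\begin{equation}\label{eq: u}
	u\text{ is purely imaginary},\qquad u\perp\mathcal H_o,\qquad\mu_u\ll\mu_{\delta_o}.
\end{equation}
The first property is \eqref{eq: imaginary}. For the second, let $g$ be a bounded real Borel function. The matrix $g(D)Q^{(L)}$ is self-adjoint and purely imaginary, so its diagonal vanishes. Letting $L\to\infty$ gives $\langle g(D)\delta_o,u\rangle=0$. For the third, if $1_I(D)\delta_o=0$ for a Borel set $I$, then $1_I(D)u=\lim Q^{(L)}1_I(D)\delta_o=0$.

Let $\omega'$ be obtained from $\omega$ by replacing $\omega_0$ with an independent copy $\omega'_0$. It has the same law as $\omega$. We write $D'$, $G'$, $u'$ and $\mathcal H_o'$ for the objects attached to $\omega'$. Let $F(z)=\langle\delta_o,G\delta_o\rangle$ and
$$
	(s,\lambda(z))=\begin{cases}\big((m_0/m_0')^{1/2},\ z(1-m_0'/m_0)\big)&\text{for the crystal,}\\ (1,\ v_0'-v_0)&\text{for the Anderson model.}\end{cases}
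$$

\begin{Lemma}\label{lem: resampling}
The resolvents $G$ and $G'$ coincide on the orthogonal complement of $\mathcal H_o'$. Moreover
$$
	XG'\delta_o=c(z)\,XG\delta_o,\qquad c(z)=\frac1{s\,(1+\lambda(z)F(z))}.
$$
\end{Lemma}

\begin{proof}
Let $P_o$ be the projection on $\delta_o$, and let $S=1+(s-1)P_o$. For the crystal, $D'=SDS$. In both models, $D'-D$ has finite rank and
\begin{equation}\label{eq: rank one}
	D'-z=S\,(D-z+\lambda(z)P_o)\,S .
\end{equation}
If $w\perp\mathcal H_o'$, then $w$ and $\psi=G'w$ both vanish at $o$. Hence \eqref{eq: rank one} gives $(D-z)\psi=S^{-1}w=w$, which is the first claim.

Next, \eqref{eq: rank one} gives $(D'-z)S^{-1}G\delta_o=s(1+\lambda F)\delta_o$. Thus $1+\lambda F\ne0$ and $G'\delta_o=c\,S^{-1}G\delta_o$. Finally $XS^{-1}=X$, because $X\delta_o=0$.
\end{proof}

\begin{Proposition}\label{prop: ac}
If the single site law is not a Dirac mass, then $\mu_u$ is almost surely singular.
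\end{Proposition}

\begin{proof}
We take the Laplace transform of the identity in Lemma~\ref{lem: ballistic}. Using
$$
	G=\ii\int_0^\infty\ed^{\ii zt}\ed^{-\ii tD}\,\dd t,\qquad G^2=-\int_0^\infty t\,\ed^{\ii zt}\ed^{-\ii tD}\,\dd t,
$$
we find
\begin{equation}\label{eq: Laplace}
	XG\delta_o=-\ii\,G^2u+\hat\rho(z),\qquad\hat\rho(z)=\ii\int_0^\infty\ed^{\ii zt}\rho_o(t)\,\dd t .
\end{equation}
By Plancherel's theorem and Lemma~\ref{lem: ballistic},
\begin{equation}\label{eq: error}
	\eta^3\,\E\int_\R\|\hat\rho(E+\ii\eta)\|^2\,\dd E=2\pi\eta^3\int_0^\infty\ed^{-2\eta t}\,\E\|\rho_o(t)\|^2\,\dd t\ \to\ 0
\end{equation}
as $\eta\to0$. The relations \eqref{eq: u}, \eqref{eq: Laplace} and \eqref{eq: error} hold for $\omega'$ as well, with a remainder $\hat\rho'$. In particular $u'\perp\mathcal H_o'$. The orthogonal complement of $\mathcal H_o'$ is invariant under $G'$, so Lemma~\ref{lem: resampling} gives $G'^2u'=G^2u'$. Inserting the two versions of \eqref{eq: Laplace} in $XG'\delta_o=c\,XG\delta_o$, we arrive at
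\begin{equation}\label{eq: key}
	\ii\,G^2(c\,u-u')=c\,\hat\rho-\hat\rho' .
\end{equation}

The operator $G$ is normal, so that $\|G^2w\|=\|G^*Gw\|$ for every $w$. The matrix $G^*G=((D-E)^2+\eta^2)^{-1}$ is real, and $u$, $u'$ are purely imaginary. Hence the real part of the vector $G^*G(cu-u')$ is $\ii\,(\im c)\,G^*Gu$, and
$$
	\|G^2(cu-u')\|\ge|\im c|\,\|G^2u\| .
$$
Together with \eqref{eq: key}, this gives
$$
	\frac{(\im c)^2}{1+|c|^2}\,\|G^2u\|^2\le\|\hat\rho\|^2+\|\hat\rho'\|^2 .
$$
By the spectral theorem, $\eta^3\|G^2u\|^2\ge\mu_u([E-\eta,E+\eta])/(4\eta)$. We multiply the last display by $\eta^3$, integrate over $E$, $\omega$ and $\omega_0'$, and use \eqref{eq: error} and Fatou's lemma along a sequence $\eta\to0$. We conclude that almost surely, for almost every $E$,
\begin{equation}\label{eq: dichotomy}
	\mu_u'(E)\ \liminf_{\eta\to0}\frac{(\im c(E+\ii\eta))^2}{1+|c(E+\ii\eta)|^2}=0 .
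\end{equation}

Suppose that $\omega_0'\ne\omega_0$. Then $\lambda(E)$ is real and non-zero for $E\ne0$. For almost every $E$ such that $\mu'_{\delta_o}(E)>0$, the limit $F(E+\ii0)$ is finite and not real. So $c(E+\ii0)$ is finite and not real, and \eqref{eq: dichotomy} forces $\mu_u'(E)=0$. For almost every $E$ such that $\mu'_{\delta_o}(E)=0$, we also have $\mu_u'(E)=0$, because $\mu_u\ll\mu_{\delta_o}$.

Thus $\mu_u$ is singular almost surely on the event $\{\omega_0'\neq\omega_0\}$. But $\mu_u$ depends on $\omega$ only, and the conditional probability of this event given $\omega$ is positive. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the: no ballistic}]
By Propositions~\ref{prop: singular} and~\ref{prop: ac}, $u=P_{\mathrm s}u=0$. By covariance, $Q\delta_b=0$ almost surely for every site $b$. For the Anderson model, this means that $Q=0$.

For the crystal, let $a$ be any node and $\psi=Q\delta_a$. For every site $b$ and every bounded real Borel function $g$,
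$$
	\langle\psi,g(D)\delta_b\rangle=\lim_L\,\langle\delta_a,g(D)Q^{(L)}\delta_b\rangle=0 .
$$
So $\psi$ is orthogonal to $\delta_b$ and to $D\delta_b$ for all sites $b$. It is then also orthogonal to $D\delta_{b'}$ for all edges $b'$, since $D\delta_{b'}$ is supported on sites. Therefore $\psi\in\ker D$, and $\psi=P_{\mathrm s}\psi=0$ by Proposition~\ref{prop: singular}.

In both cases $Q=0$, and Lemma~\ref{lem: ballistic} concludes the proof.
\end{proof}

\subsection{Finite volume}\label{subsec: finite volume}
We finally prove Proposition~\ref{prop: finite volume}, for $X=X_1$. For a box $\Lambda\subset\Z^d$, let $K_\Lambda$ be the restriction of a matrix $K$ to the sites and the inner edges of $\Lambda$, extended by zero. Let
$$
	\mathcal M_\tau^\Lambda K=\frac1\tau\int_0^\tau\ed^{\ii sD_\Lambda}K_\Lambda\ed^{-\ii sD_\Lambda}\,\dd s .
$$
We replace the index $\Lambda_N$ by $N$. For $K\in\cK_2$, \eqref{eq: ergodic} gives almost surely
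\begin{equation}\label{eq: restriction}
	\limsup_{N\to\infty}\|K_N\|_N\le\|K\|_2 .
\end{equation}
We claim that, for every integer $\tau\ge1$, almost surely,
\begin{equation}\label{eq: local limit}
	\limsup_{N\to\infty}\|\mathcal M_\tau^NV\|_N\le\|\mathcal M_\tau V\|_2 .
\end{equation}
The averages are contractions for the two norms. By \eqref{eq: restriction} applied to $V-V^{(L)}$, it is thus enough to prove \eqref{eq: local limit} with $V$ replaced by $K=V^{(L)}$.

Let $\Phi_\Lambda=\sum_{a\in\cC}\|(\mathcal M^\Lambda_\tau K)\delta_a\|^2$, and let $\Phi$ be the same quantity in infinite volume. These variables are uniformly bounded. Take a sequence of boxes that eventually contains any given finite set. For finitely supported $\psi$, we eventually have $D_\Lambda\psi=D\psi$. Since such $\psi$ form a core, $\ed^{-\ii sD_\Lambda}\to\ed^{-\ii sD}$ strongly, and $\Phi_\Lambda\to\Phi$. Consequently
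$$
	\Phi^{(n)}:=\sup\{\Phi_\Lambda:\Lambda\supset[-n,n]^d\cap\Z^d\}\ \to\ \Phi\qquad\text{as }n\to\infty,
$$
almost surely and in mean. By covariance,
$$
	\|\mathcal M^N_\tau K\|_N^2=N^{-d}\sum_{x\in\Lambda_N}\Phi_{\Lambda_N-x}(\theta_x\omega)\le N^{-d}\sum_{x\in\Lambda_N}\Phi^{(n)}(\theta_x\omega)+\Const\,\frac nN .
$$
The right side converges to $\E\Phi^{(n)}$, and $\E\Phi^{(n)}\to\E\Phi=\|\mathcal M_\tau K\|_2^2$. This proves \eqref{eq: local limit}.

Now $V_N=\ii[D_N,h]$, so that $U_N(t)^*[h,U_N(t)]=t\,\mathcal M_t^NV$. We cut the time interval into pieces of length $\tau$ and a remainder, and we recall that $X=h-Y$. This gives, for all $t$,
$$
	\|[X,U_N(t)]\|_N\le|t|\,\|\mathcal M_\tau^NV\|_N+\tau\|V_N\|_N+2\|Y_N\|_N .
$$
By \eqref{eq: restriction} and \eqref{eq: local limit}, almost surely, for all $T$ and all integers $\tau$,
$$
	\limsup_{N\to\infty}\ \sup_{|t|\le T}\ \frac1N\|[X,U_N(Nt)]\|_N\le T\,\|\mathcal M_\tau V\|_2 .
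$$
As $\tau\to\infty$, the right side tends to $T\|Q\|_2=0$. \qed

\end{document}
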